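# Homomorphism Counts from Minor-Free Graphs, Random XOR, and Roberson's Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Roberson conjectured that, for every $t$, counting homomorphisms from graphs with no $K_t$ minor does not determine a graph up to isomorphism. We prove this conjecture in a quantitative and robust form. There are pairs of $N$-vertex, bounded-degree graphs that receive the same number of homomorphisms from every graph with no clique minor of order $N^{\Omega(1)}$, although every bijection between them breaks a constant fraction of the edges. The pairs come from the reduction of O'Donnell, Wright, Wu, and Zhou from random XOR to Graph Isomorphism. The main step shows that every minor-free pullback of an expanding XOR instance is satisfiable.

## 1 Introduction

Write $\hom(F,G)$ for the number of homomorphisms from $F$ to $G$. Lovász [Lov67] showed that these numbers, as $F$ ranges over all graphs, determine $G$ up to isomorphism. Restricting $F$ to a class $\mathcal F$ gives a relaxation: $G$ and $H$ are *indistinguishable over* $\mathcal F$ if $\hom(F,G)=\hom(F,H)$ for all $F\in\mathcal F$.

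Several of the best-known relaxations of Graph Isomorphism have this form. Graphs of treewidth at most $k$ give the $k$-dimensional Weisfeiler–Leman algorithm [Dvo10, DGR18]. Planar graphs give quantum isomorphism [MR20]. Each level of the Lasserre hierarchy corresponds to a class of bounded treewidth [RoS23]. All of these classes exclude a minor, and each relaxation is known to be weaker than isomorphism [CFI92, AMR+19, OWWZ14]. It is natural to ask whether excluding a minor is always enough to cause this failure.

### 1.1 Roberson's conjecture

Roberson [Rob22] conjectured that it is.

**Conjecture.** *For every $t$, there are nonisomorphic graphs that are indistinguishable over the class of graphs with no $K_t$ minor.*

Sparsity alone does not decide the matter. Counts from graphs of bounded degree do not determine isomorphism [Rob22], but counts from 2-degenerate graphs do [Dvo10].

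The closest earlier work we know of is by Neuen and Seppelt [NS26]. They proved the conjecture for vortex-free classes, which include all classes of bounded genus. They also showed that it becomes false if minors are replaced by topological minors. Their theorem leaves out one ingredient of the Robertson–Seymour structure theorem, the *vortices*. These are faces of an embedded graph into which a graph of bounded pathwidth has been glued.

We prove the conjecture in full. Following [OWWZ14], call two graphs with equally many vertices and equally many edges *$\alpha$-isomorphic* if some bijection maps at least an $\alpha$ fraction of the edges of one to edges of the other.

**Theorem 1.1.** *There are constants $\gamma>0$ and $\Delta$ such that, for infinitely many $N$, there are $N$-vertex graphs $G$ and $H$ with equally many edges and maximum degree at most $\Delta$ for which:*

- *$\hom(F,G)=\hom(F,H)$ for every graph $F$ with no clique minor of order $\lfloor N^\gamma\rfloor$;*
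- *$G$ and $H$ are not $(1-10^{-9})$-isomorphic.*

**Corollary 1.2.** *Indistinguishability over a minor-closed class coincides with isomorphism if and only if the class contains every graph.*

Some comments are in order. First, the size of $F$ is unrestricted. Second, a polynomial bound is the right order. Lovász's argument distinguishes two nonisomorphic $M$-edge graphs using some $F$ with at most $M$ edges, so $\gamma$ cannot exceed $1/2$. Our proof allows $\gamma=1/500$. Third, the fraction $10^{-9}$ does not depend on the excluded minor, so these counts do not determine a graph even approximately. Finally, Roberson also made the stronger conjecture that every minor-closed, union-closed class is homomorphism distinguishing closed. We do not address that statement.

### 1.2 Minor-free refutations of XOR instances

O'Donnell, Wright, Wu, and Zhou [OWWZ14], building on Cai, Fürer, and Immerman [CFI92], compare the graph of a random XOR instance with the graph of its homogeneous version. The instance is far from satisfiable, so the graphs are far from isomorphic. A relaxation that cannot refute the instance also cannot tell the graphs apart.

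We use the same pair of graphs. A homomorphism $\psi$ from $F$ to the incidence graph of an instance $\mathcal C$ pulls $\mathcal C$ back to a linear system $\mathcal C^\psi$ shaped like $F$. The two graphs have equal homomorphism counts as long as these pullbacks are satisfiable. Our main technical result says that they are. The terms are defined in Section 2.

**Theorem 1.3.** *There is a polynomial $p$ with the following property. Let $\mathcal C$ be a $p(t)$-expanding XOR instance, let $F$ have no $K_t$ minor, and let $\psi$ be a homomorphism from $F$ to the incidence graph of $\mathcal C$. Then $\mathcal C^\psi$ is satisfiable.*

Here is the idea. A refutation of $\mathcal C^\psi$ gives a nonempty set of constraints of $\mathcal C$ whose left-hand sides cancel, and expansion forces this set to be large. Suppose the refutation is drawn on a surface with vortices. After simplification, every face away from the vortices is long. Without vortices, Euler's formula would now bound the size of the drawing.

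A vortex can have arbitrarily long boundary, so this count fails. To repair it, we attach a small *closed* set of variables to each face next to a vortex. We then spread these sets to neighboring faces without ever enlarging them. The key fact is that the spreading cannot stop at a face which has three consecutive edges on a single unbranched stretch of the frontier. This restores enough negative curvature for Euler's formula to apply.

Several tools are borrowed. The passage from homomorphism counts to linear systems is Roberson's [Rob22]. Closed sets and the use of expansion come from proof complexity [BW01, AR01]. Our drawings resemble the pictures used for solution groups [Slo20], and we count them as in small cancellation theory [LS77], using a tree–cotree decomposition [Epp03]. The new ingredient is the treatment of vortices.

### 1.3 Organization of the paper

Section 2 recalls the structure theorem and constructs the instances. Section 3 describes the reduction. Sections 4 and 5 prove its completeness and soundness. Section 6 proves Theorem 1.3, and Section 7 lists open questions.

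**Proof of the main theorem.** Take $\mathcal C$ from Lemma 2.2, and let $G=G_{\mathcal C}$ and $H=G_{\underline{\mathcal C}}$. These graphs have bounded degree and $N=\Theta(n)$ vertices. Theorem 1.3 and Lemma 4.1 give the first item of Theorem 1.1 whenever $p(t)\le\eta n$. Lemma 5.1 gives the second. Our polynomial satisfies $p(t)=O(t^{460})$, which allows $\gamma=1/500$.

## 2 Preliminaries

Graphs are finite and simple unless we say otherwise. We use two standard facts about a graph drawn in a closed surface of Euler genus $g$ (see [MT01]). The Euler genera of its components sum to at most $g$. Also, if it has $\kappa$ components and no isolated vertices, then

$$|V|-|E|+f\ \ge\ 2\kappa-g. \tag{1}$$

Here $f$ counts *faces*, by which we always mean the boundary walks of a thin neighborhood of the graph.

### 2.1 The structure theorem

A graph is *$k$-almost-embeddable* if, after deleting at most $k$ *apex* vertices, it is a union $\Gamma_0\cup\Gamma_1\cup\dots\cup\Gamma_h$ with $h\le k$ such that:

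- $\Gamma_0$ is drawn in a surface of Euler genus at most $k$.
- The *vortices* $\Gamma_1,\dots,\Gamma_h$ are vertex-disjoint and are assigned disjoint closed discs in the surface.
- The disc of $\Gamma_i$ meets $\Gamma_0$ exactly in the vertices $u_1,\dots,u_q$ of $\Gamma_0\cap\Gamma_i$, which lie in this order on its boundary.
- $\Gamma_i$ has a path decomposition $B_1,\dots,B_q$ with $u_j\in B_j$ and $|B_j|\le k$.

We call the indices $j$ the *positions* of the vortex. The positions whose bags contain a given vertex form its *interval*.

In a tree decomposition, the intersections of adjacent bags are the *adhesion sets*. The *torso* of a bag is the graph it induces, with each of its adhesion sets made into a clique.

**Theorem 2.1** ([RS03]; the polynomial bound is from [GSW25]). *There is $k=O(t^{115})$ such that every graph with no $K_t$ minor has a tree decomposition whose torsos are $k$-almost-embeddable and whose adhesion sets have size at most $k$.*

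The bound on adhesion sets is automatic up to a constant factor, since cliques in a $k$-almost-embeddable graph have size $O(k)$ [JW13].

### 2.2 Random XOR

Fix $r=14$. An *XOR instance* $\mathcal C$ on a variable set $\mathcal X$ consists of constraints $C$ of the form $\sum_{x\in X(C)}x=b_C$ over $\mathbb F_2$, with $|X(C)|=r$. Its *incidence graph* $I$ joins $C$ to each variable of $X(C)$. We write $\mathrm{val}(\mathcal C)$ for the largest fraction of constraints that one assignment satisfies. A constraint $C$ is *inside* $A\subseteq\mathcal X$ if $X(C)\subseteq A$.

We identify sets with vectors over $\mathbb F_2$ and write $|\cdot|$ for Hamming weight. A *chain* is a set $z$ of constraints. Its *boundary* is $\partial z=\sum_{C\in z}X(C)\in\mathbb F_2^{\mathcal X}$, and $X(z)$ denotes the union of the sets $X(C)$ for $C\in z$.

**Definition 1.** An instance is *$R$-expanding* if $I$ has girth at least 48 and $|X(z)|\ge(r-\frac54)|z|$ for every chain with $|z|\le R$.

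At least $2|X(z)|-r|z|$ variables occur in exactly one constraint of $z$. So in an $R$-expanding instance,

$$|z|\le R\quad\Longrightarrow\quad|\partial z|\ge 11.5\,|z|. \tag{2}$$

**Lemma 2.2.** *There are constants $\eta>0$ and $d$ such that, for all large $n$, some $\eta n$-expanding instance has $n$ variables, between $8n$ and $10n$ constraints, at most $d$ occurrences of each variable, and value at most $3/4$.*

*Proof.* Choose $10n$ sets of $r$ variables independently and uniformly. Expose the variables of $j$ fixed sets one at a time. Each repeats an earlier variable with probability at most $2rj/n$, and expansion fails only if there are more than $5j/4$ repeats. So the probability that some chain of size at most $\eta n$ fails to expand is at most

$$\sum_{1\le j\le\eta n}\Big(\frac{10en}{j}\Big)^j2^{rj}\Big(\frac{2rj}{n}\Big)^{5j/4}.$$

This is $o(1)$ for small $\eta$.

The expected number of cycles in $I$ of length below 48 is $O(1)$. For large $d$, the expected number of sets containing a variable with more than $d$ occurrences is at most $n/10$. So for some outcome we can delete at most $2n$ sets and obtain the required girth and degrees. Deletion preserves expansion.

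Now choose the right-hand sides of the remaining $m$ constraints at random. By Hoeffding's inequality, some assignment satisfies more than $3m/4$ of them with probability at most $2^ne^{-m/8}<1$. ∎

**Definition 2.** Let $\psi\colon F\to I$ be a homomorphism. The *pullback* $\mathcal C^\psi$ has an unknown $a_u$ for each vertex $u$ mapped to a variable. It has unknowns $a_{v,x}$, for $x\in X(C)$, for each vertex $v$ mapped to a constraint $C$. Its equations are

$$\sum_{x\in X(C)}a_{v,x}=b_C\ \text{ for each such }v,\qquad a_u+a_{v,\psi(u)}=0\ \text{ for each edge }uv.$$

## 3 Reduction from XOR to graphs

The following construction is from [OWWZ14].

**Definition 3.** The graph $G_{\mathcal C}$ has a *fiber* $V_x=\{x\mapsto0,\ x\mapsto1\}$ for each variable $x$. It has a fiber $V_C$ for each constraint $C$, consisting of the $2^{r-1}$ assignments to $X(C)$ that satisfy $C$. Every fiber is a clique. In addition, each $\alpha\in V_C$ is adjacent to $x\mapsto\alpha(x)$ for every $x\in X(C)$.

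Let $\underline{\mathcal C}$ be obtained from $\mathcal C$ by setting every $b_C$ to $0$.

**The reduction.** The instance $\mathcal C$ is mapped to the pair $(G_{\mathcal C},G_{\underline{\mathcal C}})$.

If $\mathcal C$ has $n$ variables and $m\ge n$ constraints, both graphs have $2n+2^{13}m$ vertices and

$$M=n+m\left(\binom{2^{13}}2+14\cdot2^{13}\right)<3.4\cdot10^7\,m$$

edges.

## 4 Completeness

**Lemma 4.1 (Completeness).** *Suppose $\mathcal C^\psi$ is satisfiable for every minor $F'$ of $F$ and every homomorphism $\psi\colon F'\to I$. Then $\hom(F,G_{\mathcal C})=\hom(F,G_{\underline{\mathcal C}})$.*

*Proof.* Recording which fiber each vertex is sent to turns a homomorphism from $F$ into a map $\phi\colon V(F)\to V(I)$. This map sends each edge to an edge or to a single vertex. Fix such a $\phi$, and let $L$ be the set of edges sent to a single vertex.

A homomorphism lying over $\phi$ chooses an element of the appropriate fiber for each vertex. The choices must be consistent along edges outside $L$ and different along edges in $L$. By inclusion–exclusion, the number of such homomorphisms into $G_{\mathcal C}$ is

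$$\sum_{L'\subseteq L}(-1)^{|L'|}\cdot\#\{\text{solutions of }\mathcal C^{\psi_{L'}}\}.$$

Here $\psi_{L'}$ is the homomorphism induced by $\phi$ on the minor obtained by contracting $L'$ and deleting $L\setminus L'$. The same formula holds for $\underline{\mathcal C}$.

A satisfiable linear system has as many solutions as its homogeneous version, so the two sums agree term by term. Summing over $\phi$ proves the lemma. ∎

## 5 Soundness

The decoding below is a variant of the one in [OWWZ14]. It follows the image of the all-zero solution of $\underline{\mathcal C}$, and for this reason does not need their asymmetry theorem.

**Lemma 5.1 (Soundness).** *Suppose $\mathcal C$ has $m\ge n$ constraints and $\mathrm{val}(\mathcal C)\le3/4$. Then $G_{\underline{\mathcal C}}$ and $G_{\mathcal C}$ are not $(1-10^{-9})$-isomorphic.*

*Proof.* Let $\pi$ be a bijection from $V(G_{\underline{\mathcal C}})$ to $V(G_{\mathcal C})$. If $\pi$ maps some $V_x$ onto $V_{x'}$, define $a(x')$ by $\pi(x\mapsto0)=(x'\mapsto a(x'))$. Set $a(x')=0$ for all other variables.

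Call a constraint $C$ *intact* if $\pi$ preserves every edge with an end in $V_C$. Let $C$ be intact. A clique containing a vertex of a variable fiber has at most $2^{r-2}+1$ vertices. Hence $\pi(V_C)=V_{C'}$ for some constraint $C'$.

For $x\in X(C)$, the two vertices of $V_x$ are adjacent to complementary halves of $V_C$. Their images lie outside $V_{C'}$ and have neighbors in it. So the images belong to fibers of variables of $C'$, and each has exactly half of $V_{C'}$ as neighbors. These halves are therefore complementary. Vertices belonging to different variables of $C'$ have a common neighbor in $V_{C'}$. Thus $\pi(V_x)=V_{x'}$ for some $x'\in X(C')$, and every variable of $C'$ arises in this way.

The all-zero vertex of $V_C$ is adjacent to $x\mapsto0$ for each $x\in X(C)$. Its image is therefore a satisfying assignment of $C'$ that agrees with $a$. So $a$ satisfies $C'$.

Different intact constraints give different $C'$, so at most $3m/4$ constraints are intact. Each edge meets at most one constraint fiber. Hence $\pi$ breaks at least $m/4>10^{-9}M$ edges. ∎

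## 6 Expanding instances have no minor-free refutations

In this section we prove Theorem 1.3. Throughout, $\mathcal C$ is $R$-expanding.

Given $\psi\colon F\to I$, put $X_v=\{x\}$ if $\psi(v)$ is the variable $x$, and $X_v=X(C)$ if $\psi(v)$ is the constraint $C$. For a set $Q$ of vertices, put $X_Q=\bigcup_{v\in Q}X_v$. Label each edge $e$ by the variable $\ell(e)$ to which one of its ends is mapped. This variable lies in $X_v$ for both ends $v$ of $e$.

**Definition 4.** A *certificate* on $(F,\psi)$ assigns a chain $y_v$ to each vertex so that

$$\sum_{e\ni v}\ell(e)=\partial y_v. \tag{3}$$

We require $y_v=0$ if $\psi(v)$ is a variable, and $y_v\in\{0,\{C\}\}$ if $\psi(v)=C$.

Write $y(U)=\sum_{v\in U}y_v$. By (3), $\partial y(U)$ is the sum of the labels of the edges leaving $U$.

**Lemma 6.1.** *Let $k\ge2$, $s=132r^3k^3$, and $R\ge141sk$. If $F$ has a tree decomposition as in Theorem 2.1 with parameter $k$, then every certificate on $(F,\psi)$ satisfies $|y(V(F))|\le R$.*

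*Proof of Theorem 1.3.* Take $k$ from Theorem 2.1, and let $p(t)=O(t^{460})$ be a polynomial that is at least $141sk$. If $\mathcal C^\psi$ is unsatisfiable, some set of its equations sums to $0=1$. Keep only the edges of $F$ whose equations are in this set. Put $y_v=\{\psi(v)\}$ if $v$ has a constraint equation in the set, and $y_v=0$ otherwise.

The cancellation of the unknowns is exactly (3). The right-hand sides sum to $1$, so $y(V(F))\ne0$. But $\partial y(V(F))=0$, and $|y(V(F))|\le R$ by Lemma 6.1. This contradicts (2). ∎

### 6.1 Closed sets

**Definition 5.** A set $A\subseteq\mathcal X$ is *weakly closed* if every constraint is inside $A$ or has at most one variable in $A$. It is *closed* if, in addition, $x_2\in A$ whenever $x_1,C_1,x_2,C_2,x_3$ is a path in $I$ with $x_1,x_3\in A$.

Singletons are weakly closed. So are the sets $X(C)$, by the girth condition.

**Lemma 6.2.** *If $U\subseteq\mathcal X$ and $4|U|+2\le R$, then $U$ is contained in a closed set of size at most $4r|U|$.*

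*Proof.* Start with $A=U$ and $z=\emptyset$. While $A$ is not closed, add the offending constraint, or the offending pair $C_1,C_2$, to $z$, and add their variables to $A$. A step adds one new constraint and at most $r-2$ variables, or two new constraints and at most $2r-3$ variables. So $|A|\le|U|+(r-\frac32)|z|$ at all times.

While $|z|\le R$ we also have $|A|\ge(r-\frac54)|z|$, and hence $|z|\le4|U|$. Since $|z|$ grows by at most 2 per step, this bound holds throughout. ∎

**Lemma 6.3.** *Let $A_1,\dots,A_j$ be weakly closed, with $j\le11$. If $|z|\le R$ and $\partial z\subseteq\bigcup_iA_i$, then every constraint of $z$ is inside some $A_i$.*

*Proof.* Let $z'$ consist of the constraints of $z$ that are inside no $A_i$. Then $\partial z'\subseteq\bigcup_iA_i$ as well. Each constraint of $z'$ has at most 11 variables in this union, so $|\partial z'|\le11|z'|$. By (2), $z'$ is empty. ∎

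We also note that, by expansion, at most $s$ constraints are inside any set of at most $s<R$ variables.

### 6.2 Diagrams on surfaces

Fix a closed set $P$ and an integer $s\ge\max\{|P|,r\}$ with $22s\le R$. Write $w\equiv w'$ if the vectors $w,w'\in\mathbb F_2^{\mathcal X}$ agree outside $P$. Later, $P$ will absorb the variables of the apex vertices.

**Definition 6.** A *diagram* is a graph drawn in a surface, with loops and parallel edges allowed. Each edge has a label $\ell(e)\in\mathbb F_2^{\mathcal X}$ and each node has a chain $y_v$. At each node, the labels of the incident edge-ends sum to a vector $\equiv\partial y_v$. We require the following.

- There are $h$ disjoint cycles, called *rims*, each bounding a disc with empty interior. The label of each rim edge is contained in a closed set $A\supseteq P$ with $|A|\le s$. Each rim node has $|y_v|\le s$ and at most one edge-end not on the rim.
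- Every other edge is a *wire*, labeled by a single variable outside $P$.
- Every other node is an *inner node*. It has a *type*, which is a constraint $C$ not inside $P$. Its chain is $0$ or $\{C\}$, and its wires have labels in $X(C)$.

**Lemma 6.4.** *A diagram with $h$ rims in a surface of Euler genus $g$ satisfies $\left|\sum_vy_v\right|\le70s(g+h)$.*

*Proof.* **Simplifying.** We apply three operations for as long as possible:

- Delete a loop at an inner node.
- Contract a wire joining two inner nodes of the same type, and add their chains.
- If two wires with the same label are consecutive around an inner node, detach both from the node and splice them into one wire.

Each operation gives a diagram in the same surface with the same total chain and fewer wires. At the end:

> (∗) No wire joins inner nodes of the same type, and consecutive wires around an inner node have different labels.

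A type has at least $r-1$ variables outside $P$. So an isolated inner node has chain $0$, and we delete it. By (∗), all other inner nodes have degree at least 3.

Replace each inner node by a small plane tree of nodes of degree 3, and put its chain on one of them. Label the new edges by subsets of $X(C)$, where $C$ is the type, so that the condition at each node still holds. These new edges are not counted as wires. Call the resulting graph $D$. It has maximum degree 3, and every label has weight at most $s$.

**Marking faces.** We mark some faces $\Phi$ of $D$ and give each a vector $c(\Phi)$. All marked faces other than the rim discs also receive a closed set $A(\Phi)\supseteq P\cup c(\Phi)$ of size at most $s$.

1. Mark the $h$ rim discs, with $c=0$.
2. For each other face $\Phi$ containing a rim edge, choose one such edge $e$. Mark $\Phi$, put $c(\Phi)=\ell(e)$, and let $A(\Phi)$ be a closed set for $e$ as in Definition 6.
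3. Suppose an unmarked face $\Phi$ is separated from a marked face $\Phi'$ by a wire whose label $x$ lies in $A(\Phi')$. Mark $\Phi$, and put $c(\Phi)=c(\Phi')+x$ and $A(\Phi)=A(\Phi')$. Repeat for as long as possible.

Let $T$ be the set of edges used in steps 2 and 3. Let $\beta$ be the number of unmarked faces, and put $c=0$ on them. Then $D$ has $h+|T|+\beta$ faces.

Now add to each edge label the vectors $c(\cdot)$ of the faces on its two sides. Each corner contributes twice at its node, so the condition at each node is preserved. The new labels have weight at most $3s$, and they vanish on $T$.

Let $D'=D-T$. If we delete the edges of $T$ in the order they were used, each deletion merges two different faces. So no deleted edge is a bridge, and $D'$ has the same number $\kappa$ of components as $D$.

Let $D^\circ$ be obtained from $D'$ by repeatedly deleting nodes of degree at most 1. A *branch node* is a node of degree 3 in $D^\circ$; let $\nu$ be the number of them. A *segment* is a path of nodes of degree 2 in $D^\circ$, together with the trees of $D'$ hanging from these nodes.

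**Claim 6.5.** *If $U$ is the node set of a segment or of a tree component of $D'$, then $|y(U)|\le7s$.*

**Claim 6.6.** *Every unmarked face has at least 12 corners at branch nodes.*

**Counting.** If $\kappa_0\le\kappa$ components of $D'$ are trees, then $|V(D')|-|E(D')|=\kappa_0-\nu/2$. Applying (1) to $D$ gives

$$\kappa_0-\nu/2+h+\beta\ge2\kappa-g.$$

Each branch node has three corners, so Claim 6.6 gives $\beta\le\nu/4$. Therefore

$$\nu/4+\kappa\le g+h.$$

The nodes of $D$ can be partitioned into $\nu$ branch nodes, at most $3\nu/2$ segments between branch nodes, and at most $\kappa$ components that are trees or single segments. There are at most $5\nu/2+\kappa\le10(g+h)$ parts. By Claim 6.5, each contributes at most $7s$ constraints. ∎

### 6.3 From torsos to diagrams

*Proof of Lemma 6.1.* Root the tree decomposition. For a tree node $\tau$ with bag $V_\tau$, let $S_\tau$ be its adhesion set with its parent, which is empty at the root. Let $U_\tau$ be the set of vertices that occur only in bags at or below $\tau$.

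Then $U_\tau$ is the disjoint union of $V_\tau\setminus S_\tau$ and the sets $U_\sigma$ for the children $\sigma$ of $\tau$. Every edge leaving $U_\sigma$ ends in $S_\sigma$, so $\partial y(U_\sigma)\subseteq X_{S_\sigma}$.

We prove $|y(U_\tau)|\le R$ by induction from the leaves. At the root this is the lemma. Fix $\tau$, and assume the bound for its children.

**The network.** Write the torso at $\tau$ as in Section 2.1. A maximal family of disjoint $K_{3,3}$ subgraphs of $\Gamma_0$ has at most $k$ members, since each has positive Euler genus. Let $Z$ consist of their vertices, the apex vertices, and $S_\tau$. Then $|Z|\le8k$.

Delete $Z$ from $\Gamma_0$, from the vortices, and from their bags, but keep every position as a point on the boundary of its disc. Now $\Gamma_0$ has no $K_{3,3}$ subgraph. By Lemma 6.2, choose a closed set $P\supseteq X_Z$ with $|P|\le32r^2k$.

For each position $j$ of each vortex, define

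$$W_j=B_j\cup\{v\in V(\Gamma_0): v\text{ has at least three }\Gamma_0\text{-neighbors in }B_j\}.$$

Any three vertices have at most two common neighbors in $\Gamma_0$, so $|W_j|\le k+2\binom k3\le k^3$. By Lemma 6.2, choose a closed set $A_j\supseteq P\cup X_{W_j}$ with $|A_j|\le s$.

The *network* $\mathcal N$ is obtained from $\Gamma_0$ by identifying each remaining $u_j$ with position $j$ and joining consecutive positions around each disc. We call its vertices *sites*. A position $j$ carries the set $A_j$, and any other site $v$ carries the set $X_v$. For $x\notin P$, let $\mathcal N_x$ be the subgraph induced by the sites whose sets contain $x$.

The *home* of a vertex $v\in V_\tau\setminus Z$ is its interval if $v$ lies in a vortex, and is the site $v$ otherwise. If $x\in X_v\setminus P$, the home of $v$ lies in one component of $\mathcal N_x$, which we denote by $[v]_x$. Vertices adjacent in the torso have homes that meet or are adjacent. Hence

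$$[v]_x=[w]_x\quad\text{if }vw\text{ is a torso edge and }x\in(X_v\cap X_w)\setminus P. \tag{4}$$

**Placing the constraints.** The chain $y(U_\tau)$ is the sum of the $y_v$ with $v\in V_\tau\setminus S_\tau$ and the chains $y(U_\sigma)$ of the children. Discard from these summands all constraints inside $P$. This changes the sum in at most $s$ coordinates, and it removes every $y_v$ with $v\in Z$. Place each remaining $y_v$ at a site in the home of $v$. The next claim places the rest.

**Claim 6.7.** *Let $\sigma$ be a child of $\tau$. Each remaining constraint $C$ of $y(U_\sigma)$ can be placed at a site whose set contains $X(C)$, so that the following holds for each $x\notin P$. A single component of $\mathcal N_x$ contains the sites of all these constraints that involve $x$, and the homes of all $v\in S_\sigma$ with $x\in X_v$.*

Call this component $[\sigma]_x$. If there are no such constraints or vertices, leave it undefined. In that case no edge labeled $x$ leaves $U_\sigma$.

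Fix $x\notin P$ and a component $K$ of $\mathcal N_x$. Let $Y$ consist of the vertices $v\in V_\tau\setminus Z$ with $x\in X_v$ and $[v]_x=K$, together with the sets $U_\sigma$ with $[\sigma]_x=K$. No edge labeled $x$ has an end in $Z$. So by (4) and Claim 6.7, no edge labeled $x$ leaves $Y$. Thus $x\notin\partial y(Y)$, which means that an even number of the constraints placed in $K$ involve $x$.

In a connected graph, every even set of vertices is the set of odd-degree vertices of some edge set. We can therefore choose edges of $\mathcal N_x$ that have odd degree exactly at the sites where an odd number of placed constraints involve $x$. If there are no such sites, choose no edges. Put $x$ in the labels of the chosen edges.

Do this for every $x\notin P$, and give each site the sum of the constraints placed there. At each site, the labels now sum to a vector that agrees outside $P$ with the boundary of its chain.

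**The diagram.** Replace each edge of $\Gamma_0$ by parallel wires, one for each variable in its label. The disc boundaries are the rims. Stretch each position $j$ into a path along its rim, so that each node has at most one wire, and put the chain of $j$ on one of these nodes. The new rim edges can be labeled by subsets of $A_j$ so that the condition at each node holds. The chain of $j$ consists of constraints inside $A_j$, so it has size at most $s$.

Any other site $v$ with no wires has chain $0$, and we delete it. Otherwise $v$ becomes an inner node. Its type is $\psi(v)$ if this is a constraint. If $\psi(v)$ is a variable, its type is any constraint involving that variable, and its chain is $0$. In both cases the type is not inside $P$, because it involves the label of a wire.

This is a diagram with $g,h\le k$. By Lemma 6.4,

$$|y(U_\tau)|\le140sk+s\le R.$$

This completes the induction. ∎

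### 6.4 Proof of the claims

*Proof of Claim 6.5.* Call a node set $U$ *light* if $|y(U)|\le7s$. Suppose $U$ is the disjoint union of one node and at most three light sets, and at most two edges of $D'$ leave $U$. Then $|y(U)|\le22s\le R$ and $|\partial y(U)|\le2\cdot3s+|P|\le7s$. By (2), $U$ is light.

Applying this from the leaves upward shows that every hanging tree and every tree component is light. A segment is built from a shorter, possibly empty, segment by adding one node and at most one hanging tree. At most two edges leave it. So every segment is light as well. ∎

*Proof of Claim 6.6.* Let $\Phi$ be an unmarked face. Every face at a rim node contains a rim edge and is therefore marked. So $\Phi$ visits only nodes that come from inner nodes.

The original labels of the wires along $\Phi$, and the types between them, trace a closed walk in $I$. By (∗) this walk never backtracks. The girth condition shows that $\Phi$ passes through at least 24 wires.

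No edge of $\Phi$ is in $T$, and each node on $\Phi$ has two edge-ends on $\Phi$. Hence all edges of $\Phi$ survive in $D^\circ$. The same holds for every unmarked face.

It suffices to show that, for any three consecutive wires $e_1,e_2,e_3$ on $\Phi$, there is a branch node between $e_1$ and $e_3$. Suppose not. Let $x_1,x_2,x_3$ be their original labels. By (∗) and the girth condition, these lie on a path $x_1,C_1,x_2,C_2,x_3$ in $I$.

At each node of this stretch, the third edge is absent from $D^\circ$, so it lies on no unmarked face. The other two corners at that node therefore belong to marked faces. It follows that the face $\Phi_i$ on the other side of $e_i$ is marked, for $i=1,2,3$. It is not a rim disc, since it contains a wire.

Put $A_i=A(\Phi_i)$. Step 3 of the marking did not reach $\Phi$, so

$$x_i\notin A_i\qquad(i=1,2,3). \tag{5}$$

The new label of $e_i$ is $x_i+c(\Phi_i)$. The nodes between $e_1$ and $e_2$, with their hanging trees, form a segment. By Claim 6.5, its chain $z$ has size at most $R$, and

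$$\partial z\equiv x_1+x_2+c(\Phi_1)+c(\Phi_2).$$

Apply Lemma 6.3 to $A_1$, $A_2$, $\{x_1\}$ and $\{x_2\}$, recalling that $P\subseteq A_1$. No constraint is inside a singleton, so every constraint of $z$ is inside $A_1$ or $A_2$. Hence $\partial z\subseteq A_1\cup A_2$. Since $x_1\ne x_2$, the displayed relation gives $x_1\in A_1\cup A_2$. By (5), $x_1\in A_2$.

The same argument for $e_3$ and $e_2$ gives $x_3\in A_2$. Since $A_2$ is closed, $x_2\in A_2$. This contradicts (5). ∎

*Proof of Claim 6.7.* Let $Q=S_\sigma\setminus Z$. This is a clique in the torso. By (4), for each $x\notin P$, all vertices $v\in Q$ with $x\in X_v$ have the same component $[v]_x$. Vertices of $Z$ have $X_v\subseteq P$ and can be ignored.

If a remaining constraint of $y(U_\sigma)$ is inside $X_v$ for some $v\in Q$, place it in the home of $v$. Call the other remaining constraints *exceptional*. If there are none, we are done.

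Otherwise, recall that $|y(U_\sigma)|\le R$ and $\partial y(U_\sigma)\subseteq P\cup X_Q$. Lemma 6.3, applied to $P$ and the sets $X_v$ for $v\in Q$, shows that $|Q|\ge11$. Applied to $A_j$ and the sets $X_v$ for $v\in Q\setminus B_j$, it shows the following:

> (†) If $|Q\setminus B_j|\le10$, then every exceptional constraint is inside $A_j$.

We next find a position $j_0$ with $|Q\setminus B_{j_0}|\le6$. Divide $Q$ into classes, one for each vortex and a singleton for each vertex outside the vortices. Edges between different classes lie in $\Gamma_0$. If every class had at most two vertices, we could group the classes into two sides of size at least three, giving a $K_{3,3}$ in $\Gamma_0$. So some class has at least three vertices. For the same reason, at most two vertices of $Q$ lie outside that class.

In this class, take the three vertices whose intervals end first, and let $j_0$ be the last of their three right endpoints. At most two intervals of the class end before $j_0$. A vertex whose interval starts after $j_0$ shares no bag with the three chosen vertices, so it is joined to all of them in $\Gamma_0$. There are at most two such vertices. Thus $|Q\setminus B_{j_0}|\le6$.

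Place all exceptional constraints at $j_0$, as (†) allows. It remains to prove that $j_0\in[v]_x$ whenever $v\in Q$ and $x\in X_v\setminus P$ occurs in an exceptional constraint. This is clear if $v\in B_{j_0}$. Otherwise there are two cases.

*Case 1: $v$ has at least five $\Gamma_0$-neighbors in $B_{j_0}$.* These neighbors are among the vertices $u_j$ of this vortex. Three of them have positions on the same side of $j_0$, say $j_0\le j_1<j_2<j_3$; the other side is symmetric. All three lie in $B_j$ for every $j_0\le j\le j_1$. For these $j$ we have $v\in W_j$, and so $x\in A_j$. The path along the rim from $j_0$ to $j_1$, followed by the edge $u_{j_1}v$, lies in $\mathcal N_x$.

*Case 2: $v$ has at most four $\Gamma_0$-neighbors in $B_{j_0}$.* Let $Q'$ be $Q\cap B_{j_0}$ with these neighbors removed. Then $|Q\setminus Q'|\le10$, so $Q'$ is nonempty. Each vertex of $Q'$ is joined to $v$ by an edge of this vortex. So $v$ lies in the vortex, and the interval of each vertex of $Q'$ contains $j_0$ and meets the interval of $v$. Therefore $Q'\subseteq B_j$ for every $j$ from $j_0$ to the nearest point of the interval of $v$. By (†), all these positions lie in $\mathcal N_x$.

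In both cases $j_0\in[v]_x$. ∎

## 7 Conclusions

We have shown that excluding any minor, even a clique of polynomial order, prevents homomorphism counts from determining a graph, exactly or approximately.

The exponent $\gamma$ is small mainly because of the bounds in the structure theorem. For surfaces alone nothing is lost. Lemma 6.4 with $P=\emptyset$, $s=r$ and $h=0$ shows that our graphs are indistinguishable over all graphs of Euler genus at most $\eta n/980$. This is optimal up to a constant factor for bounded-degree graphs, because a graph with $O(N)$ edges has Euler genus $O(N)$.

It would be interesting to know whether Theorem 1.1 holds for clique minors of order $\Omega(\sqrt N)$. This would probably require a proof of Theorem 1.3 that finds the minor directly. For graphs of unbounded degree, one can ask whether the order of the excluded clique can be linear in $N$.
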